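# Transmission eigenvalues determine the shape and the index of a generic analytic convex scatterer

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Weyl law shows that the interior transmission eigenvalues determine a weighted volume of a scatterer. We prove that they determine the scatterer itself within a generic class of homogeneous, strictly convex bodies with analytic boundary. The result holds in every dimension $d\ge2$ and requires no symmetry. For generic smooth convex bodies, the spectrum determines the index, the width, and the Taylor series of the boundary at both ends of the chord realizing the width. The proof rests on a Poisson formula for the transmission problem. A ray can cross this chord at either of two speeds, and the small denominators of the rays that mix the two speeds separate the Taylor coefficients.

## 1. Introduction

Transmission eigenvalues arise in inverse scattering theory as the frequencies at which the far field operator of a penetrable body may fail to be injective. Their direct spectral theory is well developed. It covers discreteness [Sy], location [Vo] and the Weyl law [PV]. For continuous anisotropic coefficients, Nguyen and Nguyen [NN] proved the Weyl law and the completeness of the generalized eigenfunctions. See [CCH, CV] for surveys. The Weyl law recovers one number, a weighted volume. As in Kac's problem for drums, one would like to know whether the spectrum determines the whole body.

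This paper answers that question for generic homogeneous convex bodies. Let $\Omega\subset\mathbb R^d$, $d\ge2$, be bounded and convex, with smooth boundary $\Gamma$ whose second fundamental form is positive definite. Let $n>1$ be a constant and set $N=\sqrt n$. A number $\lambda\ne0$ is a transmission eigenvalue if there is a non-zero pair $(u_1,u_N)\in[L^2(\Omega)]^2$ with

$$\Delta u_1+\lambda u_1=0,\qquad \Delta u_N+\lambda n u_N=0,\qquad u_1-u_N\in H^2_0(\Omega).\tag{1.1}$$

These are the non-zero eigenvalues of $\mathcal P=\operatorname{diag}(-\Delta,-n^{-1}\Delta)$ with the boundary conditions of (1.1). Two pairs $(\Omega,n)$ and $(\tilde\Omega,\tilde n)$ are *isospectral* if they have the same transmission eigenvalues, real and complex, with the same algebraic multiplicities.

The inverse spectral problem for (1.1) has been studied mainly for a radial index in a known ball, where it reduces to an ordinary differential equation [MP, AGP, CL, BDJZ]. The index in a given non-spherical domain is considered in [Ch]. Colbrook and Drysdale [CD] study the shapes that minimize the eigenvalue of least modulus. For the Dirichlet Laplacian, Zelditch [Ze] proved uniqueness in a generic class of analytic plane domains with a mirror symmetry. Hezari and Zelditch [HZ] treated higher dimensions, assuming the symmetries of an ellipsoid. We know of no published result that recovers a non-symmetric shape from its transmission eigenvalues.

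Our class of bodies is described by the branching billiard that Lakshtanov and Vainberg [LV1] associated with the transmission problem.

**Definition 1.** A *piece of colour* $c\in\{1,N\}$ is an oriented chord of $\Omega$ or an oriented geodesic arc of $\Gamma$. Its momentum is $c$ times its unit tangent. A *ray* is a finite chain of pieces such that, at each junction, the two momenta have the same projection onto the tangent space of $\Gamma$. It is *closed* if the last piece joins the first in this way. If $\ell_c(\gamma)$ is the Euclidean length of the part of $\gamma$ of colour $c$, the *length* of $\gamma$ is $T(\gamma)=\ell_1(\gamma)+N\ell_N(\gamma)$.

Let $L$ be the width of $\Omega$, that is, the least distance between parallel supporting hyperplanes. It is realized by a chord $[p_+,p_-]$ normal to $\Gamma$ at both ends. After a similarity, $p_+=(0,0)$ and $p_-=(0,1)$ in $\mathbb R^{d-1}\times\mathbb R$. Near these points $\Gamma$ is given by

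$$(x,f_+(x))\quad\text{and}\quad(y,1-f_-(y)),\qquad f_\pm(0)=0,\quad\nabla f_\pm(0)=0.\tag{1.2}$$

**Definition 2.** The pair $(\Omega,n)$ is *admissible* if the following hold for some such chord and coordinates.

- **(A1)** The number $n$ and the Taylor coefficients of orders two and three of $f_\pm$ are algebraically independent over $\mathbb Q$. Moreover, $n$ is not a ratio of two Dirichlet eigenvalues of $\Omega$.
- **(A2)** If $j,l\ge1$ and $j+l$ is even, every closed ray of length $(j+lN)L$ runs along $[p_+,p_-]$.
- **(A3)** If $\ell>0$, and $(j+N)\ell$ and $(1+jN)\ell$ are lengths of closed rays for every odd $j\ge1$, then $\ell\ge L$.

Here is the main result.

**Theorem 1.** *Let $(\Omega,n)$ and $(\tilde\Omega,\tilde n)$ be admissible and isospectral, with real-analytic boundaries. Then $n=\tilde n$, and $\Omega$ and $\tilde\Omega$ are congruent.*

It follows from a statement about smooth bodies.

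**Theorem 2.** *Let $(\Omega,n)$ and $(\tilde\Omega,\tilde n)$ be admissible and isospectral. Then $n=\tilde n$ and $L=\tilde L$. After an isometry, the two chords coincide and the boundaries have contact of infinite order at both ends.*

The hypotheses are generic.

**Theorem 3.** *Let $\mathcal H$ be a real Fréchet space, continuously embedded in $C^\infty(\mathbb S^{d-1})$ and containing the polynomials. Let $\mathcal K\subset\mathcal H$ be the open set of support functions of bodies as above. Then the admissible pairs contain a dense $G_\delta$ subset of $\mathcal K\times(1,\infty)$.*

One can take for $\mathcal H$ the space $C^\infty(\mathbb S^{d-1})$, or the functions with a bounded holomorphic extension to a fixed complex neighbourhood of the sphere. In the second case all the bodies are analytic.

**Remark 1.** The normalization $n>1$ is needed, because $(\Omega,n)$ and $(\sqrt n\,\Omega,1/n)$ are isospectral. As in [Ze], uniqueness is proved within the generic class. We do not exclude that an admissible body is isospectral to a non-admissible one.

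The strategy is as follows. For the Laplacian, a bouncing ball orbit and its iterates supply too few invariants, which is why symmetries are assumed in [Ze, HZ]. In (1.1) each crossing of the chord can have either colour. The wave trace therefore has a singularity at every $(j+lN)L$, and each one is a sum of stationary phase expansions over words in the two colours. By (A1), an identity between these sums persists when the index and the curvatures move to complex values. We move them to values at which the Hessian degenerates only for the words with one block of each colour. The leading pole then gives a cohomological equation for the chord length function, and this equation determines the boundary.

Working at a bouncing ball orbit and arguing by induction on the Taylor coefficients follows [GM, Ze]. The transversality arguments are in the spirit of [PS].

Section 2 fixes the notation, and Section 3 contains the trace formula. Section 4 studies the linearized rays along the chord. Theorems 1 and 2 are proved in Section 5, and Theorem 3 in Section 6.

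## 2. Notations

We write $\lambda=k^2$ and use the transform $\int e^{ikt}f(t)\,dt$. A distribution is *causal* if it vanishes for $t\ll0$. The outward normal is $\nu$.

A tilde marks objects attached to the second body. A subscript $r$ denotes the homogeneous part of degree $r$ of a Taylor series. The index $a$ runs over $1,\dots,d-1$, and $\sigma\in\{\pm1\}^{d-1}$ acts by changing the signs of coordinates. For complex vectors, $|y|^2$ means $y\cdot y$. A *block* is a maximal run of one colour.

The *excess* of a monomial $k^bx^\beta$ is $|\beta|-3b$. It is additive under products.

## 3. A trace formula for the transmission problem

### 3.1. Preliminaries

For $\operatorname{Im}k>0$, let $\Pi_cf$ be the solution of $(\Delta+c^2k^2)u=0$ with $u|_\Gamma=f$. Set $\Lambda_c=\partial_\nu\Pi_c$. By Green's formula,

$$M:=k^{-2}(\Lambda_1-\Lambda_N)=(n-1)\Pi_1^{t}\Pi_N .$$

This is an elliptic pseudodifferential operator of order $-1$, equal to its transpose. The derivative $\partial_\lambda^iM$ has order $-1-2i$.

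**Lemma 1.** *There is $\gamma_0$ such that $M:H^s(\Gamma)\to H^{s+1}(\Gamma)$ is invertible for $\operatorname{Im}k\ge\gamma_0$. The norm of the inverse grows at most polynomially in $k$.*

*Proof.* The operator $(\partial_t^2-\Delta)(n\partial_t^2-\Delta)$ is strictly hyperbolic. The conditions $\varphi=\partial_\nu\varphi=0$ satisfy the uniform Lopatinski condition, because $1$ and $\eta$ are independent modulo any quadratic polynomial in $\eta$. Sakamoto's estimate [Sa] therefore bounds $e^{-\gamma t}\varphi$ in $L^2$ by $e^{-\gamma t}$ times the right-hand side, for $\gamma\ge\gamma_0$. Applying it to slowly cut off time-harmonic functions gives

$$\|\varphi\|_{L^2}\le C\|(\Delta+k^2)(\Delta+nk^2)\varphi\|_{L^2},\qquad\varphi\in H^4\cap H^2_0,\quad\operatorname{Im}k\ge\gamma_0.$$

Now $\varphi=\Pi_1f-\Pi_Nf$ solves the homogeneous fourth-order equation. On $\Gamma$ it satisfies $\varphi=0$, $\partial_\nu\varphi=k^2Mf$ and $\Delta\varphi=(n-1)k^2f$. Lifting the boundary data and using elliptic regularity gives the bound for large $s$. Duality and interpolation give it for all $s$. ∎

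The lemma also follows from the analysis of Vodev [Vo]. It shows that $M$, $M^{-1}$ and $E=M^{-1}\partial_kM$ are transforms of causal operators on $\mathbb R\times\Gamma$. We denote these by the same letters.

**Lemma 2.** *The trace $\Theta(t)=\operatorname{tr}E(t)$ is a distribution on $t>0$. If $(\Omega,n)$ and $(\tilde\Omega,n)$ are isospectral, then $\Theta-\tilde\Theta$ is singular only at lengths of one-colour closed rays of $\Omega$ or $\tilde\Omega$.*

*Proof.* We use a differentiated form of the trace identity of [PV]. Let $\mathcal P_D$ be the Dirichlet realization of $\operatorname{diag}(-\Delta,-n^{-1}\Delta)$, with eigenvalues $\mu$. Set $\Pi=(\Pi_1,\Pi_N)$ and $\Pi^\sharp F=\partial_\nu(u_N-u_1)$, where $(u_1,u_N)=(\mathcal P_D-\lambda)^{-1}F$. Then

$$\lambda(\mathcal P-\lambda)^{-1}=\lambda(\mathcal P_D-\lambda)^{-1}+\Pi M^{-1}\Pi^\sharp,\qquad \Pi^\sharp\Pi=-\partial_\lambda(\lambda M).$$

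Each derivative in $\lambda$ gains two Sobolev orders. For $m>d$, the $m$-th derivatives are thus of trace class, with polynomial bounds. Lidskii's theorem and cyclicity give

$$\sum_i\partial_\lambda^m\frac{\lambda_i}{\lambda_i-\lambda}=\sum_\mu\partial_\lambda^m\frac{\mu}{\mu-\lambda}-\frac12\operatorname{tr}\partial^m_\lambda(kE),$$

where the $\lambda_i$ are the transmission eigenvalues. After inverse transformation, $\partial_\lambda=(2k)^{-1}\partial_k$ is undone on $t>0$ by a multiple of $t^{-1}\partial_t$. Hence $\Theta$ is well defined there. Moreover, $\partial_t\Theta$ is a multiple of $\sum\sqrt\mu\sin(t\sqrt\mu)$ plus a distribution determined by the $\lambda_i$. By the Poisson relation [AM], this sum is singular only at lengths of one-colour closed rays. ∎

### 3.2. Propagation of singularities

Consider a covector of $\mathbb R\times\Gamma$ with frequency $k$ and tangential part $\xi$. For $k\ne0$ its momentum is $\xi/k$. It is hyperbolic, glancing or elliptic for the colour $c$ according as $|\xi|$ is less than, equal to or greater than $c|k|$.

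Let $u_c$ be the causal solution of $c^2\partial_t^2u=\Delta u$ with Dirichlet data $f$. We use the following facts about its boundary wave front set $WF_b$; see [Hö, Chapter 24].

1. Singularities travel along chords, and the end points of a singular chord lie in $WF_b(u_c)$.
2. Consider an elliptic point, or a hyperbolic point whose incoming chord is regular. There $u_c$ is regular if $f$ is, and $\partial_\nu u_c=B_cf$ microlocally. The operator $B_c$ is pseudodifferential, with principal symbol $\sqrt{|\xi|^2-c^2(k+i0)^2}$.
3. (Gliding rays [AM, MS].) In normal coordinates let $P=D_y^2-R(y)$ have the principal symbol of the wave operator, with $R$ tangential. Suppose that $P\varphi$ and $\varphi|_{y=0}$ are regular at a glancing point $\zeta\in WF_b(\varphi)$. Then $WF_b(\varphi)$ contains an arc of the gliding ray around $\zeta$. The proof in [MS] uses the tangential calculus, so the lower order part of $R$ may be pseudodifferential.

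**Lemma 3.** *Let $f,g$ be causal, with $Mf=g$. Every point of $WF(f)$ either lies in $WF(g)$ or is reached from $WF(g)$ along a ray, the time increasing by the length of the ray. The same holds with $f$ and $g$ interchanged.*

*Proof.* Near $k=0$ the full symbol of $B_c$ depends on $c$ and $k$ only through $c^2k^2$. So $B_1-B_N=k^2B$ with $B$ elliptic, and $\partial_t^2(Bf-g)$ is regular at all points with $k=0$. By causality so is $Bf-g$. This settles such points.

For $k\neq0$, the last assertion of the lemma is the propagation theorem for the Dirichlet problem. It remains to prove the first.

*Step 1: A local alternative.* Let $\mathcal W$ be the boundary part of $WF_b(u_1)\cup WF_b(u_N)$. It contains $WF(f)$. Take $\zeta\in\mathcal W\setminus WF(g)$, and suppose that no singular chord arrives at $\zeta$.

If $\zeta$ were glancing for neither colour, then $(B_1-B_N)f$ would be regular at $\zeta$. Since $B_1-B_N$ is elliptic there, this would give $\zeta\notin\mathcal W$. So $\zeta$ is glancing for one colour $c$.

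Apply fact 2 to the other colour. It shows that $\zeta\in WF_b(u)$ for $u=u_c$, and that near $\zeta$ we have $D_yu=Bu$ on the boundary, with $B$ of order one and elliptic. After conjugation by a function, $Pu=(D_y^2-R)u=0$. Extend $B$ independently of $y$ and set $\varphi=(D_y-B)u$. Then $\varphi|_{y=0}$ is regular near $\zeta$, and

$$(D_y+B)\varphi=(R-B^2)u,\qquad P\varphi=\big([D_y,R]+[R,B]\big)u .$$

The symbol of $R$ vanishes at $\zeta$, so $R-B^2$ is elliptic there. The first identity then shows that $u$ and $\varphi$ have the same singularities near $\zeta$. It also turns the second identity into $P\varphi=A_0D_y\varphi+A_1\varphi$, with $A_i$ tangential of order $i$. Conjugation by an elliptic tangential operator of order zero removes $A_0$. By fact 3, $\mathcal W$ contains an arc of the gliding ray ending at $\zeta$.

*Step 2: Tracing backwards.* Start from a point of $WF(f)$. Follow a singular chord backwards whenever one arrives. Otherwise glide backwards until one does, or until $WF(g)$ is met. By causality the total time is bounded.

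Each change of colour involves a chord of colour $N$ with tangential momentum at most $1$. Such chords have length bounded below. An infinite path would therefore end in a billiard trajectory of finite length with infinitely many reflections.

This is impossible (compare [Ha]). The grazing angles $\theta_i$ are comparable to the chord lengths and satisfy $\theta_{i+1}\ge\theta_i(1-C\theta_i)$. So $\sum\theta_i<\infty$ would force $\inf\theta_i>0$. Hence $WF(g)$ is reached after finitely many pieces. ∎

Limits of one-colour rays of bounded length are rays [Hö, Section 24.3], and the number of changes of colour is bounded in terms of the length. The relation in Lemma 3 is therefore closed. It is also transitive, so it governs $E$ as well.

Take a microlocal partition of unity $\sum A_i^2=1$ commuting with time translations. Then $\Theta=\sum\operatorname{tr}(A_iEA_i)$ modulo smooth functions. Suppose that no ray of length $T$ joins the support of $A_i$ to itself. By the closed graph theorem, $A_iEA_i$ has a smooth kernel near time $T$. Refining the partition, we obtain the following.

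**Proposition 1.** *The singularities of $\Theta$ lie at lengths of closed rays. The singularity at $T$ depends only on $E$ microlocalized near the closed rays of length $T$.*

### 3.3. The singularities produced by the chord

Assume (A1) and (A2), and let $L=1$. The distance between the two points in (1.2) is

$$\mathcal L(x,y)=\sqrt{|x-y|^2+(1-f_+(x)-f_-(y))^2}.\tag{3.1}$$

A *word* of type $(j,l)$ is a sequence $w=(c_1,\dots,c_m)$ with $j$ letters $1$ and $l$ letters $N$, where $m=j+l$ is even. Words are taken up to cyclic shifts by an even number of places. Attach to $w$ variables $x_i\in\mathbb R^{d-1}$, $i\in\mathbb Z/m$, lying near $p_+$ for odd $i$ and near $p_-$ for even $i$. Set

$$\Phi_w=\sum_ic_i\,\mathcal L[x_i,x_{i+1}],$$

where the bracket means that the variable near $p_+$ is put first. Let $H_w$ be the Hessian of $\Phi_w$ at $0$, and let $\Delta_w=\det H_w$. By (A1), $\Delta_w\ne0$; see Section 4. Define

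$$\mathbb E_w(F)=\exp\Big(\frac i{2k}\langle H_w^{-1}\partial,\partial\rangle\Big)F(0).$$

**Proposition 2.** *Let $j,l\ge1$ with $j+l$ even. Let $T=j+lN$, and let $\chi$ be a cutoff near $T$. As $k\to+\infty$,*

$$\int e^{ikt}\chi\Theta\,dt\sim C_{j,l}\,\partial_k\big(e^{ikT}W_{j,l}\big),\qquad W_{j,l}=\sum_{w\text{ of type }(j,l)}C_w\,\epsilon_w\,\Delta_w^{-1/2}\,\mathbb E_w(e^{S_w}),\tag{3.2}$$

$$S_w=ik\sum_{r\ge3}(\Phi_w)_r+\sum_i\log\alpha_i(x_i,x_{i+1};k).$$

*The constant $C_{j,l}\neq0$ does not depend on the body. The $\epsilon_w$ are roots of unity, determined by the signature of $H_w$ and the choice of square root. The $C_w$ are units of $\mathbb Q[N^{\pm1},(N\pm1)^{-1}]$, independent of the body. The amplitude $\alpha_i$ depends only on $c_i$, $c_{i+1}$ and the parity of $i$, and has the following properties.*

- **(P1)** *$\alpha_i=1+O(|x_i|^2+|x_{i+1}|^2)+O(k^{-1})$. Thus every monomial of $\log\alpha_i$ has excess at least $2$.*
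- **(P2)** *The coefficient of $k^{-b}x^\beta$ in $\log\alpha_i$ involves only derivatives of $f_\pm$ at $0$ of order at most $|\beta|+b+2$.*

*Proof.* By Proposition 1 and (A2), we may work near normal incidence at $p_\pm$, for bounded times. Put $q_c=\sqrt{c^2-|\xi/k|^2}$. Waves leaving the boundary have Neumann operator $B_c$, with principal symbol $-ikq_c$. Arriving waves have Neumann operator $B_c'$, with principal symbol $ikq_c$.

Let $U_c$ map the trace of a leaving wave to its trace on arrival at the other end. Representing the wave as a single layer potential gives $U_c=G_c(B_c-B_c')$. Here the kernel of $G_c$ is the outgoing fundamental solution of $\Delta+c^2k^2$, taken between the two ends.

If the leaving wave has trace $\varphi$, the Dirichlet and Neumann data are $(1+U_c)\varphi$ and $(B_c+B_c'U_c)\varphi$. Hence

$$\Lambda_1-\Lambda_N=(B_1-B_N)(1+X),\qquad X=\sum_cY_cU_c(1+U_c)^{-1},$$

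where $Y_1=(B_1-B_N)^{-1}(B_1'-B_1)$ and $Y_N=-(B_1-B_N)^{-1}(B_N'-B_N)$. Each $U_c$ causes a positive delay, so only finitely many terms of the Neumann series matter. By Lemma 3, the resulting parametrix gives $E$ modulo smooth terms.

Traces localized at the chord are cyclic. So at positive times $\operatorname{tr}E$ equals $\partial_k\operatorname{tr}\log(1+X)$. Let $U=\operatorname{diag}(U_1,U_N)$, and let $\mathcal R$ be the matrix with entries $\mathcal R_{c'c}=\delta_{c'c}+Y_c$. The identity $\operatorname{tr}\log(1+AB)=\operatorname{tr}\log(1+BA)$ gives

$$\operatorname{tr}\log(1+X)=\operatorname{tr}\log(1+\mathcal RU)-\sum_c\operatorname{tr}\log(1+U_c).$$

Since $N$ is irrational, only the terms of type $(j,l)$ in $-\frac1m\operatorname{tr}(\mathcal RU)^m$ contribute at $T$. At normal incidence the principal symbol of $\mathcal R$ is

$$\frac1{N-1}\begin{pmatrix}N+1&-2N\\2&-N-1\end{pmatrix}.$$

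By cyclicity, each term is the trace of a product of operators $(B_{c'}-B'_{c'})\mathcal R_{c'c}G_c$. The kernel of such an operator is a non-zero constant times $k^{(d-1)/2}e^{ikc\mathcal L}\alpha$. Stationary phase gives (3.2). The number $C_w$ is a positive rational multiple of the product of the matrix entries along $w$.

The principal part of $\alpha$ is a function of $\mathcal L$, of $|\nabla f_\pm|^2$, and of the squared length of the tangential momentum. All three are stationary at $0$, which gives (P1).

The symbols of $B_c$ and $B_c'$ come from factorizing the Helmholtz operator in graph coordinates. Their terms of order $1-b$ involve $b+1$ derivatives of $f_\pm$. In compositions, in parametrices, and in the action on $e^{ikc\mathcal L}$ times an amplitude, each further power of $k^{-1}$ costs at most one more derivative. This gives (P2). ∎

A word is a *two-block word* if it has one block of each colour. There are two of each type, according to the end at which the block of colour $1$ starts, and they have the same $C_w$. For odd $j$ they are reverses of each other, so they also have the same $\epsilon_w$. Types $(j,1)$ and $(1,j)$ contain no other words. Therefore

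$$\Theta\ \text{ is singular at }(j+N)L\text{ and at }(1+jN)L\text{ for every odd }j.\tag{3.3}$$

## 4. The linearized rays and their resonances

### 4.1. Normal coordinates

We have $\mathcal L_2=\frac12K_+x\cdot x+\frac12K_-y\cdot y-x\cdot y$, where $K_\pm=I-\nabla^2f_\pm(0)$. By (A1), the number $N$ and the eigenvalues $K_a^2$ of $K_-K_+$ are algebraically independent.

The eigenvectors of $K_-K_+$ are $K_+$-orthogonal. So a complex substitution $(x,y)\mapsto(Px,P^{-T}y)$ gives

$$\mathcal L_2=\sum_a\Big(\frac{K_a}2(x_a^2+y_a^2)-x_ay_a\Big),\qquad K_a=\cosh\vartheta_a,\quad z_a=e^{\vartheta_a}.$$

We call these *normal coordinates*. The substitution changes neither $\Delta_w$ nor the value of $\mathbb E_w(e^{S_w})$. The Hessian $H_w$ splits into cyclic Jacobi matrices $H_{w,a}$. The determinant of $H_{w,a}$ is a polynomial in $K_a$ with leading coefficient $\prod(c_{i-1}+c_i)$. In particular, $\Delta_w\ne0$.

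A link from $x$ to $y$ has initial direction $\eta=y-Kx$ and final direction $\eta'=Ky-x$. Let $\mathcal B(x,\eta)=(y,\eta')$. This linear map has eigenvalues $z_a^{\pm1}$ and preserves each $I_a=\eta_a^2-x_a^2\sinh^2\vartheta_a$.

The kernel of $H_{w,a}$ consists of the closed sequences of links for which $c\eta$ is continuous at each vertex. By the discrete Hill formula, $\det H_{w,a}=\pm\prod c_i\,(\operatorname{tr}\mathcal M-2)$, where $\mathcal M$ is the monodromy in the variables $(x_a,c\eta_a)$. For a two-block word,

$$\operatorname{tr}\mathcal M=2\cosh j\vartheta_a\cosh l\vartheta_a+(N+N^{-1})\sinh j\vartheta_a\sinh l\vartheta_a.\tag{4.1}$$

### 4.2. A cohomological equation

Let $r\ge3$. A *gauge term* of degree $r$ is a polynomial

$$V_+(x)\cdot\partial_x\mathcal L_2+V_-(y)\cdot\partial_y\mathcal L_2,$$

with $V_\pm$ homogeneous of degree $r-1$. It contains only the bidegrees $(r,0)$, $(r-1,1)$, $(1,r-1)$ and $(0,r)$. If it has no mixed monomials, then $V_\pm=0$.

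For a polynomial $Q(x,y)$ of degree $r$, let $Q_\pm(x,\eta)$ be its value on the link that starts near $p_\pm$ with data $(x,\eta)$.

**Lemma 4.** *Let $Q$ be homogeneous of degree $r\ge 3$. There are homogeneous polynomials $g_\pm(x,\eta)$, odd in $\eta$, and a polynomial $\rho$ in the $I_a$ such that*

$$Q_\pm=g_\mp\circ\mathcal B-g_\pm+\rho.\tag{4.2}$$

*For odd $r$, $\rho=0$ and $g_\pm$ are unique. Set $h_\pm(x,\xi)=Ng_\pm(x,\xi/N)-g_\pm(x,\xi)$. If $h_\pm=0$ and $\rho=0$, then $Q$ is a gauge term.*

*Proof.* Monomials in the eigencoordinates of $\mathcal B$ are multiplied by $z^\gamma$, with $\gamma\in\mathbb Z^{d-1}$. We have $z^\gamma\ne\pm1$ unless $\gamma=0$, and then the monomial is a product of the $I_a$. So the sum and the difference of the two equations (4.2) can be solved monomial by monomial.

Let $J(x,\eta)=(x,-\eta)$. Then $J\mathcal BJ=\mathcal B^{-1}$ and $Q_\pm=Q_\mp\circ J\mathcal B$. Hence $-g_\pm\circ J$ is also a solution, and averaging makes $g_\pm$ odd.

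In passing from $g_\pm$ to $h_\pm$, a monomial of degree $b$ in $\eta$ is multiplied by $N^{1-b}-1$. Thus $h_\pm=0$ forces $g_\pm=V_\pm(x)\cdot\eta$. If also $\rho=0$, then $Q=V_-(y)\cdot\eta'-V_+(x)\cdot\eta$, which is a gauge term. ∎

### 4.3. Resonances

Now regard $z$ and $N$ as complex variables. Put $\tau_j(z)=(z^j-1)/(z^j+1)=\tanh(j\vartheta/2)$.

A *resonance* is a point $(z,N,\tau,j,l)\in\mathbb C^{d-1}\times\mathbb C\times\mathbb C^{d-1}\times\mathbb N^2$ with the following properties: $l>j\ge1$, the sum $j+l$ is even, $N$ and each $z_a$ are transcendental, and

$$\tau_a=\tau_j(z_a)=-N\tau_l(z_a)\quad\text{for all }a.$$

At a resonance, take $v\in\mathbb C^{d-1}$ and set $\xi_a=-\tau_av_a\sinh\vartheta_a$. Direct computation gives

$$\mathcal B^j(v,\xi)=(v,-\xi),\qquad\mathcal B^l(v,-\xi/N)=(v,\xi/N).$$

These two blocks form a null vector $\Psi(v)=(v_a\psi^a)_a$ of the Hessian of a two-block word, with $\psi^a\in\ker H_{w,a}$. Let $\iota,\iota'\in\{\pm\}$ be the ends at which the colour changes. They are equal exactly when $j$ is even. Summing (4.2) along the two blocks gives

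$$\sum_ic_i\,Q[\Psi_i,\Psi_{i+1}]=(h_\iota+h_{\iota'})(v,\xi)+j\rho(v,\xi)+lN\rho(v,\xi/N).\tag{4.3}$$

**Lemma 5.** *(a) At a resonance, let $w$ have type $(j,l)$. If $w$ is a two-block word, then $\ker H_{w,a}=\mathbb C\psi^a$. Otherwise $H_{w,a}$ is invertible.*

*(b) The resonances with $j$ of a given parity are Zariski dense.*

*Proof.* (a) A two-dimensional kernel would mean $\mathcal M=I$. The off-diagonal entries would then give $\sinh j\vartheta_a=-N^{\pm1}\sinh l\vartheta_a$ for both signs. This is impossible, since $N$ and $z_a$ are transcendental.

Let $w$ have at least two blocks of colour $N$. Substitute $N=-\tau_j(z)/\tau_l(z)$ in $\det H_{w,a}$. The result is a rational function of $z$ over $\mathbb Q$, so it suffices to show that it is not identically zero.

Let $\vartheta\to i\pi/l$, so that $N\to0$. Divide the determinant by $N$ to the power of the number of interior vertices of the blocks of colour $N$. The limit is a product over the blocks. A block with $b$ links contributes the Neumann determinant $\sinh\vartheta\sinh b\vartheta$ if its colour is $1$. It contributes the Dirichlet determinant $\sinh b\vartheta/\sinh\vartheta$ if its colour is $N$. All blocks have $0<b<l$, so the limit is not zero.

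(b) Let $\Xi\ne0$ be a polynomial of degree $D$. Choose $j>D$ and $l>j+D(j+1)$ of the given parity, and a transcendental $N$, such that $\Xi(\cdot,N,\cdot,j,l)\ne0$.

The rational function $\tau_j/\tau_l$ has degree at least $l-j$. Since $N$ is transcendental, the equation $\tau_j/\tau_l=-N$ has at least $l-j$ distinct roots, all transcendental. Let $\mathcal Z\subset\mathbb C^2$ be the set of the corresponding points $(z,\tau_j(z))$.

A non-zero polynomial of degree at most $D<j$ does not vanish identically on the graph of $\tau_j$, and has at most $D(j+1)$ zeros there. So it does not vanish on $\mathcal Z$. Applying this to one pair $(z_a,\tau_a)$ at a time, we find that $\Xi$ does not vanish on $\mathcal Z^{d-1}$. ∎

## 5. Determination of the index and of the shape - Proof of Theorems 1 and 2

### 5.1. The index, the width and the quadratic terms

**Lemma 6.** *Isospectral admissible pairs have the same index and the same width. For $L=1$ they have the same series $W_{j,l}$ and the same numbers $K_a^2$, up to order.*

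*Proof.* *Step 1: The index.* We compare the real eigenvalues with all the eigenvalues; see [LV2] for signed counts and [CD] for a related use of dilations. Assume $0\in\Omega$. For $\lambda>0$, Rellich's identity applied to (1.1) gives

$$\int_\Omega\big(n|u_N|^2-|u_1|^2\big)=\frac{n-1}2\int_\Gamma(x\cdot\nu)|u_1|^2 .$$

The right side is positive, since otherwise $\lambda$ and $n\lambda$ would both be Dirichlet eigenvalues. By Green's formula, the left side vanishes if the eigenfunction lies in the range of $\mathcal P-\lambda$. So positive eigenvalues have no Jordan chains.

The map $(u_1,u_N)\mapsto u_1-u_N$, followed by a dilation, identifies the eigenspace at $k^2$ with the kernel of $(\Delta+1)(\Delta+n)$ on $H^2_0(k\Omega)$. The eigenvalues of this self-adjoint operator are continuous and non-increasing in $k$, and positive for small $k$. Each vanishes at most once, because the transmission eigenvalues are discrete.

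So the number of transmission eigenvalues in $(0,k^2)$ equals the number of negative eigenvalues of this operator. By the usual Weyl law it is asymptotic to $c_d|\Omega|(N^d-1)k^d$, where $c_d=(2\pi)^{-d}|B_1|$. The number of all transmission eigenvalues with $|\lambda|\le k^2$ is asymptotic to $c_d|\Omega|(N^d+1)k^d$ [PV, Theorem 1.1]. The ratio determines $N$.

*Step 2: The width.* By (3.3), $\tilde\Theta$ is singular at $(j+N)\tilde L$ and $(1+jN)\tilde L$ for odd $j$. By (A2), these are not lengths of one-colour closed rays of $\tilde\Omega$. By Lemma 2 and Proposition 1, they are lengths of closed rays of $\Omega$. So (A3) gives $\tilde L\ge L$, and by symmetry $\tilde L=L$.

Normalize $L=1$. Lemma 2, (A2) and (3.2) now give $W_{j,l}=\tilde W_{j,l}$.

*Step 3: The quadratic terms* (compare [Fr]). The leading term of $W_{2m+1,1}$ determines $\Delta_w^2$. By (4.1), it therefore determines the sequence

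$$\prod_a\big(A_az_a^{2m}-2+A_a'z_a^{-2m}\big)^2,\qquad m\ge0,$$

where $A_aA_a'\ne0$. An exponential polynomial in $m$ determines the bases that occur in it. Here these bases generate the free abelian group on the $z_a^2$. In that group their convex hull is the cube $[-2,2]^{d-1}$. The cube determines the $z_a^2$ up to order and inversion, and hence the $K_a^2$. ∎

We can thus choose normal coordinates in which $\tilde{\mathcal L}_2=\mathcal L_2$. This equality is preserved by the sign changes $(x,y)\mapsto(\sigma x,\sigma y)$ and by the exchange of the two ends.

### 5.2. Extraction of the leading pole

The next statement concerns only the formal series (3.2). It therefore still applies after formal changes of variables that preserve $\tilde{\mathcal L}_2$, $\tilde{\mathcal L}_3$ and (P1).

**Proposition 3.** *(a) After a sign change and possibly an exchange of the ends for the second body, $\tilde{\mathcal L}_3=\mathcal L_3$.*

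*(b) Let $r\ge4$. Suppose that $\mathcal L$ and $\tilde{\mathcal L}$ agree below degree $r$, and that the $\log\alpha_i$ and $\log\tilde\alpha_i$ agree in excess less than $r-3$. Then $\tilde{\mathcal L}_r-\mathcal L_r$ is a gauge term.*

*Proof.* Take $r=3$ in case (a).

*Step 1: Specialization.* Fix an integer $s_0$, large in terms of $d$ and $r$. The coefficients of $k^0,\dots,k^{-s_0}$ in the $W_{j,l}$ and $\tilde W_{j,l}$ involve a finite list of Taylor coefficients, the same for all $(j,l)$. Let $\mathcal A\subset\mathbb C$ be the $\overline{\mathbb Q}$-algebra generated by

- this list,
- the numbers $z_a^{\pm1}$, $N^{\pm1}$ and $(N\pm1)^{-1}$,
- the coefficients of the polynomials that Lemma 4 provides for $\mathcal L_3$, $\tilde{\mathcal L}_3$ and $\tilde{\mathcal L}_r-\mathcal L_r$.

The $\overline{\mathbb Q}$-homomorphisms $\mathcal A\to\mathbb C$ form an irreducible variety $Z$. The map $(z,N):Z\to\mathbb C^d$ is dominant, by algebraic independence.

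Let $\Xi\in\mathcal A[\tau,j,l]$ be non-zero. Use generic smoothness, Chevalley's theorem and Lemma 5(b). They give a smooth point $o\in Z$ and a resonance over it, with $j$ of any prescribed parity, such that $(z,N)$ is a submersion at $o$ and $\Xi\neq0$ there. We call this a *resonant point avoiding $\Xi$*. Identities with coefficients in $\mathcal A$, such as (4.2), hold at $o$. Hence so does (4.3).

*Step 2: The two-block words.* Fix such a point and $s\le s_0$. The coefficient of $k^{-s}$ in $W_{j,l}-\tilde W_{j,l}=0$ reads

$$\Delta^{-1/2}G+\sum_{w'}\Delta_{w'}^{-1/2}G_{w'}=0.$$

Here $\Delta$ is the common determinant of the two two-block words, $G\in\mathcal A[1/\Delta]$ collects their contributions, and $w'$ runs over the other words. Also $G_{w'}\in\mathcal A[1/\Delta_{w'}]$.

The product of the left side over all choices of the square roots is an element of a localization of $\mathcal A$, and it is zero. So at each point of $Z$ where the determinants do not vanish, the identity holds for some choice of the roots. By Lemma 5(a), the terms with $w'$ are bounded near $o$. It follows that

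$$G=O(|\Delta|^{1/2})\quad\text{near }o.\tag{5.1}$$

*Step 3: The leading pole.* For a two-block word put $F_w=\epsilon_we^{S_w}-\tilde\epsilon_we^{\tilde S_w}$. Suppose that both $F_w$ have no terms of excess less than $e$, where $0\le e\le r-3$. Let $F_w^e$ be the part of excess $e$.

A monomial $k^bx^\beta$ contributes to the coefficient of $k^{-s}$ in $\mathbb E_w$ only if $|\beta|=2(b+s)$. It then carries $|\beta|/2$ factors $H_w^{-1}$, and $|\beta|/2$ equals $3s$ minus its excess. So the terms of $G$ with the most factors $H_w^{-1}$ come from $F_w^e$, and there are $3s-e$ such factors.

Take a local holomorphic section of $Z\to\mathbb C^d$ through $o$, and keep $N$ fixed. Then $\det H_{w,a}$ is a non-constant function of $z_a$ alone, hence an open map. At $o$ the adjugate of $H_{w,a}$ is a non-zero multiple of $\psi^a\otimes\psi^a$. Given arbitrary non-zero numbers $\kappa_a$, we can therefore approach $o$ in such a way that

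$$\delta H_{w,a}^{-1}\to\kappa_a\,\psi^a\otimes\psi^a\qquad\text{as }\delta\to0 .$$

Suppose $3s\ge e$. Multiply (5.1) by $\delta^{3s-e}$ and let $\delta\to0$. We find that $\big(\sum\kappa_a\partial_{v_a}^2\big)^{3s-e}$ annihilates the coefficient of $k^{2s-e}$ in $\sum_wF^e_w(\Psi(v);k)$. This coefficient is homogeneous of degree $2(3s-e)$ in $v$. Since the $\kappa_a$ are arbitrary, its part that is even in every $v_a$ vanishes. The powers of $k$ of the other parity have odd degree in $v$, and so have no such part. Hence

$$\sum_w\sum_\sigma F^e_w(\Psi(\sigma v);k)=O(k^{2s_0-e})\qquad\text{as }k\to0,$$

the first sum being over the two two-block words.

Let $\phi_w(v)=(\Phi_w)_3(\Psi(v))$, and define $\tilde\phi_w$ likewise. In the two cases used below,

$$F^0_w=\epsilon_we^{ik\phi_w}-\tilde\epsilon_we^{ik\tilde\phi_w},\qquad F_w^e=\epsilon_w\,(S_w-\tilde S_w)^e\,e^{ik\phi_w},\tag{5.2}$$

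where $(S_w-\tilde S_w)^e$ is the part of excess $e$. After multiplication by $k^e$, the sum above is an exponential polynomial in $k$. It solves a linear differential equation with constant coefficients, whose order is bounded in terms of $d$ and $r$. For $s_0$ large it must therefore vanish identically:

$$\sum_w\sum_\sigma F^e_w(\Psi(\sigma v);k)=0\quad\text{at }o.\tag{5.3}$$

*Step 4: Proof of (a).* Let $h_\pm$ and $\tilde h_\pm$ be associated with $\mathcal L_3=-f_{+,3}(x)-f_{-,3}(y)$ and with $\tilde{\mathcal L}_3$. By (4.3), $\phi_w=(h_\iota+h_{\iota'})(v,\xi)$.

Let $b_{\pm,a}$ be the coefficient of $\xi_a^3$ in $h_\pm$. The pair $b_{\pm,a}$ depends linearly on the coefficients of $x_a^3$ and $y_a^3$ in $\mathcal L_3$, and on no others. This linear map is invertible. Indeed, for a combination $Q$ of these two monomials, the $h_\pm$ are multiples of $\xi_a^3$, and they vanish only if $Q=0$, by Lemma 4. By (A1),

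$$b_{\pm,a}\ne0,\qquad b_{+,a}\ne\pm b_{-,a}.\tag{5.4}$$

Consider the polynomials $\phi_w(\sigma v)\in\mathcal A[\tau,v]$. By (5.4), for even $j$ all $2^d$ of them are distinct. For odd $j$ the two words give the same polynomial and the same $\epsilon_w$, and the $2^{d-1}$ polynomials obtained by varying $\sigma$ are distinct. Choose $\Xi$ so that they remain distinct, as polynomials in $v$, at resonant points avoiding $\Xi$.

At such a point, (5.3) with $e=0$ shows that the exponents of the two bodies coincide. That is,

$$\prod_{w,\sigma}\big(Y-\phi_w(\sigma v)\big)=\prod_{w,\sigma}\big(Y-\tilde\phi_w(\sigma v)\big).$$

This identity then holds in $\mathcal A[\tau,v,Y]$. Otherwise we could multiply $\Xi$ by a non-zero coefficient of the difference and reach a contradiction.

Take $j$ even. By unique factorization, after an exchange of the ends and a sign change we have $\tilde h_+=h_+$ and $\tilde h_-=h_-\circ\sigma$ for some $\sigma$. Now take $j$ odd. We get $(b_{+,a}+\sigma_ab_{-,a})^2=(b_{+,a}+b_{-,a})^2$, so $\sigma$ is the identity by (5.4).

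By Lemma 4, $\tilde{\mathcal L}_3-\mathcal L_3$ is a gauge term. It has no mixed monomials, so it is zero.

*Step 5: Proof of (b).* Take $j$ even, and a resonant point at which the $\phi_w(\sigma v)=\tilde\phi_w(\sigma v)$ are distinct. Identity (5.3) with $e=0$ gives $\epsilon_w=\tilde\epsilon_w$ for both two-block words. The hypotheses now allow $e=r-3$, with $F^e_w$ given by the second formula in (5.2).

Exponentials with distinct exponents are independent over Laurent polynomials in $k$. So (5.3) gives $(S_w-\tilde S_w)^e(\Psi(v);k)=0$ for each of the two words.

The coefficient of $k^1$ in this expression is $-i$ times the sum (4.3) for $Q=\tilde{\mathcal L}_r-\mathcal L_r$. With $h_\pm$ and $\rho$ now associated with this $Q$, we obtain

$$2h_\pm(v,\xi)+j\rho(v,\xi)+lN\rho(v,\xi/N)=0,\qquad\xi_a=-\tau_av_a\sinh\vartheta_a .$$

As in Step 4, this holds in $\mathcal A[\tau,j,l,v]$. Hence $\rho=0$ and $h_\pm=0$, and Lemma 4 applies. ∎

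### 5.3. Proof of Theorem 2

By Lemma 6 and Proposition 3(a), after possibly exchanging the ends there is a complex matrix $O$ such that $\tilde{\mathcal L}(Ox,O^{-T}y)$ and $\mathcal L(x,y)$ agree through degree three.

*Step 1: $O$ is real and orthogonal.* By (P1), Proposition 3(b) applies with $r=4$. So the difference in degree four is a gauge term, with cubic vector fields $V_\pm$.

Substitute $x-V_+(x)$ and $y-V_-(y)$ for $x$ and $y$ in the data of the second body. Formal stationary phase expansions are invariant under such substitutions, provided the amplitudes are multiplied by the Jacobians. This invariance is a polynomial identity in the Taylor coefficients, so it holds over $\mathbb C$. The Jacobians are $1+O(|x|^2)$, so (P1) is preserved.

The phases now agree through degree four. By Proposition 3(b) with $r=5$, their difference in degree five is a gauge term. It therefore has no part of bidegree $(3,2)$.

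The substitution did not affect that part, because $\tilde{\mathcal L}_3$ has no mixed monomials. By (3.1), the part of bidegree $(3,2)$ of $\mathcal L$ is $\frac12f_{+,3}(x)|y|^2$. Since $\tilde f_{+,3}(Ox)=f_{+,3}(x)\neq0$, we get $|O^{-T}y|^2=|y|^2$. Thus $O^TO=I$.

The conjugate matrix $\bar O$ also matches the two functions through degree three. So $O^{-1}\bar O$ preserves $\mathcal L_2$ and $\mathcal L_3$. Since the $K_a^2$ are distinct, it is a sign change in normal coordinates. Since the coefficients of the $x_a^3$ are non-zero, it is the identity. Hence $O$ is real.

*Step 2: Induction.* Return to the original data and rotate $\tilde\Omega$ by $O^{-1}$. Then $\tilde f_\pm$ and $f_\pm$ agree through degree three.

Suppose that they agree below degree $r\ge4$. By (P2), the logarithms of the amplitudes agree in excess less than $r-3$. By Proposition 3(b),

$$\tilde{\mathcal L}_r-\mathcal L_r=(f_{+,r}-\tilde f_{+,r})(x)+(f_{-,r}-\tilde f_{-,r})(y)$$

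is a gauge term. It has no mixed monomials, so it vanishes. The two Taylor series therefore coincide. ∎

### 5.4. Proof of Theorem 1

By Theorem 2 and analyticity, after an isometry the boundaries coincide near $p_+$. The support functions then agree on an open subset of the sphere. They are analytic and the sphere is connected, so they are equal. ∎

## 6. Genericity of admissible pairs - Proof of Theorem 3

### 6.1. Preliminaries

We parametrize $\Gamma$ by its normal, using the support function $h$. A variation $\dot h$ is then the normal velocity of the boundary. "Generic" means outside a countable union of closed nowhere dense sets.

To a closed ray $\gamma$ we attach a positive measure $\mu(\gamma)$ on $\Gamma$. Each end of a chord of colour $c$ contributes an atom, whose mass is the modulus of the normal component of the momentum. Each arc contributes $c$ times its normal curvature times arc length.

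**Lemma 7.** *For generic $(h,N)$ the following holds. Let $\theta(N)=(j+lN)/(j'+l'N)$, with non-negative integers $j,l,j',l'$ and non-zero denominator. If closed rays satisfy $T(\gamma)=\theta(N)T(\gamma')$, then*

$$\mu(\gamma)=\theta(N)\mu(\gamma'),\qquad\ell_N(\gamma)=\theta'(N)T(\gamma')+\theta(N)\ell_N(\gamma').$$

*Proof.* Cut the arcs into pieces shorter than the injectivity radius. A closed ray is then a critical point of a smooth function $\mathcal F$ of its junctions, namely a weighted sum of Euclidean and intrinsic distances. There are countably many types of such functions. At a critical point, the derivative of $\mathcal F$ in the direction $\dot h$ is $\int\dot h\,d\mu(\gamma)$, and its derivative in $N$ is $\ell_N(\gamma)$.

Fix two types and $\theta$, and put $\mathcal G=\mathcal F-\theta\mathcal F'$. Fix a direction $e$, which is either a monomial in $\mathcal H$ or the $N$ direction. Consider the parameters for which $\mathcal G$ has a critical point in the junction variables with $\mathcal G=0$ and $\partial_e\mathcal G\neq0$. They form a countable union of closed sets.

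On a line $(h,N)+se$, these parameters are critical values of $s$ restricted to the smooth hypersurface $\{\mathcal G=0,\ \partial_s\mathcal G\ne0\}$. By Sard's theorem they form a null set. So the closed sets are nowhere dense.

Outside all these sets, $\partial_e\mathcal G=0$ for every $e$ at the points in question. Since polynomials separate measures, this is the assertion. ∎

Let $\mathcal V(h)$ be the set of vertices of periodic billiard trajectories. For distinct $x,y\in\Gamma$, let $\pi(x,y)$ be the length of the projection of $(y-x)/|y-x|$ onto $T_x\Gamma$.

**Lemma 8.** *For generic $(h,N)$ and all $x,y,y'\in\mathcal V(h)$ with $y,y'\ne x$, we have $N\pi(x,y)\ne1$. Moreover, $N\pi(x,y)=\pi(x,y')$ only if both sides vanish.*

*Proof.* Let $x_1,\dots,x_m$ be the distinct vertices of a periodic trajectory. They form a critical point of a function $\sum m_{ii'}|x_i-x_{i'}|$ with non-negative integer weights. At such a point the Euclidean gradient in $x_i$ is a positive multiple of $\nu(x_i)$.

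Polynomial variations of $h$ of bounded degree can keep the points $x_i$ on the boundary, to first order, while tilting their normals independently. They therefore change the tangential gradients arbitrarily. By parametric transversality, for generic $h$ all these critical points are non-degenerate. Then $\mathcal V(h)$ is countable, and only countably many $N$ are excluded.

The excluded pairs $(h,N)$ form a countable union of closed sets. By what we have just shown, none of these sets has an interior point. ∎

### 6.2. Proof of Theorem 3

*Step 1: (A1).* On an open dense subset of $\mathcal K$, the function $h(\omega)+h(-\omega)$ has a unique, non-degenerate pair of minima $\pm\omega_0$. Choose the coordinates (1.2) locally as smooth functions of $\omega_0$.

Small polynomial variations that vanish to first order at $\pm\omega_0$ keep the chord fixed. They change the derivatives of orders two and three of $h$ at these points freely. By the Legendre transform, they also change those of $f_\pm$ freely. So each non-zero rational polynomial in these coefficients and $n$ vanishes on a closed nowhere dense set. The same is true of each equation $n\mu_i(h)=\mu_{i'}(h)$ between Dirichlet eigenvalues.

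*Step 2: (A2).* Let $\gamma'$ be the chord $[p_+,p_-]$ traversed back and forth in colour $1$. Apply Lemma 7 with $\theta=(j+lN)/2$. If $T(\gamma)=(j+lN)L$, then $\mu(\gamma)$ is supported in $\{p_+,p_-\}$. So $\gamma$ has no arcs and no other vertices.

*Step 3: (A3).* For odd $j$, let $\gamma_j$ and $\gamma^j$ be closed rays of lengths $(j+N)\ell$ and $(1+jN)\ell$. Define $b$ by $\ell_N(\gamma_1)=\ell+(1+N)b$. Lemma 7 with $\gamma'=\gamma_1$ gives

$$\ell_N(\gamma_j)=\ell+(j+N)b,\qquad\ell_1(\gamma^j)=\ell-N(1+jN)b,\qquad\mu(\gamma_j)=\frac{j+N}{1+N}\,\mu(\gamma_1).$$

The first two quantities are non-negative for all odd $j$, so $b=0$. Thus $\gamma_1$ has both colours, and $\ell_N(\gamma_j)=\ell$ for all $j$.

Let $V$ be the finite set of atoms of $\mu(\gamma_1)$. All chords of all the $\gamma_j$ have their ends in $V$. Hence the number of chords of colour $N$ in $\gamma_j$ is bounded independently of $j$, and so is the number of blocks.

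On the other hand, the mass of $\mu(\gamma_j)$ at each $x\in V$ tends to infinity. So for large $j$, some block of colour $1$ leaves $x$ twice along the same chord. This block follows a periodic billiard trajectory. It follows that $V\subset\mathcal V(h)$.

By Lemma 8, every change of colour in $\gamma_1$ therefore occurs at normal incidence. A block of colour $N$ in $\gamma_1$ is thus a billiard path $x_0,\dots,x_m$, normal to $\Gamma$ at both ends, of Euclidean length at most $\ell$.

Summing the changes of direction along this path gives $\sum m_i\nu(x_i)=0$, with all $m_i>0$. No translate of the path can lie in the open set $\Omega$. Indeed, a translation vector $e$ doing this would satisfy $e\cdot\nu(x_i)<0$ for all $i$.

We finish with a classical covering argument (compare [Ba]). The set $\overline\Omega-\overline\Omega$ contains the ball of radius $L$. So a segment of length $s$ lies in a translate of $(s/L)\overline\Omega$. Taking the Minkowski sum over its segments, we see that the path lies in a translate of $(\ell/L)\overline\Omega$. If $\ell<L$, this set fits inside $\Omega$, which is a contradiction. Hence $\ell\ge L$.

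Since $\mathcal K\times(1,\infty)$ is a Baire space, the theorem follows. ∎
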